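\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The three-dimensional Coulomb mean-field limit on arbitrary time intervals, up to the removal of a few particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ point charges, or point masses, which move in $\R^3$ under the exact inverse square law in the mean-field scaling. The initial data are independent, and there is no cutoff and no noise. At discrete times we remove the groups of particles which belong to a short explicit list. First we check that, in the repulsive case, independent Vlasov characteristics form no such group with probability tending to one. Secondly, we prove that on any bounded time interval the interacting system loses at most $N^{1/3+\varepsilon}$ particles. Finally we show that the empirical measure converges to the solution of the Vlasov--Poisson system, and that its deviation follows the linearized equation up to an error $N^{-2/3+\varepsilon}$. In particular the fluctuations are Gaussian. For the system without removal, the mean-field limit was recently obtained by He and Lin on a short time interval. We do not prove that removal can be dispensed with on longer intervals.
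\end{abstract}

\tableofcontents

\section{Introduction and earlier results}

This paper is about Newton's equations
\begin{equation}\label{Newton}
\left\{
\begin{array}{rcl}
\dot x_i&=&v_i,\\[2pt]
\dot v_i&=&\displaystyle\frac1N\sum_{j\neq i}K(x_i-x_j),
\end{array}
\right.
\qquad K(x):=\pm\frac{x}{|x|^3},
\end{equation}
for $N$ particles $z_i=(x_i,v_i)\in\R^3\times\R^3$. The sign $+$ gives the repulsive case and the sign $-$ the attractive one. The initial data $z_i(0)$ are independent, with a common density $f_0$. As $N\to\infty$, the empirical measure is expected to converge to the solution of the Vlasov--Poisson system
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K*\rho,\qquad \rho=\int_{\R^3}f\,dv .
\end{equation}

For smooth forces, this convergence is due to Braun and Hepp \cite{BH} and to Dobrushin \cite{Dob}, and \cite{BH} also contains a central limit theorem. Forces of size $|x|^{-\alpha}$ with $\alpha<1$ were treated by Hauray and Jabin \cite{HJ}, bounded forces by Jabin and Wang \cite{JW}, and locally square integrable forces by Bresch, Duerinckx and Jabin \cite{BDJ}. Duerinckx and Jabin \cite{DJ} then obtained both the limit and the fluctuations for the two-dimensional Coulomb force.

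In three dimensions, the results which hold on arbitrary time intervals truncate the force below a distance $N^{-\beta}$. Lazarovici and Pickl \cite{LP} reached $\beta<1/3$, Grass \cite{Grass} reached $\beta<7/18$, and Feistl-Held and Pickl \cite{FP} reached $\beta<5/12$. Such a cutoff alters about $N^{2-2\beta}$ encounters per unit time, which is much more than one per particle. Let us also mention the monokinetic case, settled by Duerinckx and Serfaty \cite{Ser}, and particles with velocity diffusion, for which we refer to \cite{FW} for the limit and to \cite{CLT} for the fluctuations.

The closest results to ours are those of He and Lin \cite{HL1,HL2}. They prove the mean-field limit for \eqref{Newton} itself, for both signs and for $f_0\in C_c^\infty(\R^6)$, on an explicit short interval $[0,T_0(f_0)]$. Their proof controls the response of the whole system to a change in the initial data. It covers one initial interval, and it reaches a prescribed time only for sufficiently dilute data.

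One obstacle to iterating such a result is that independence is lost at positive times. Liouville's theorem bounds the number of particles which are in an unlikely position at one given time. It does not prevent a few such particles from hitting many others in succession. Our observation is that this changes if the offending particles are removed. Liouville's theorem then applies to all the removal times at once, and the small probabilities attached to different times multiply.

\section{Statement of the main results}

We fix $T>0$ and a positive classical solution $f$ of \eqref{VP} on $[0,T]$, of unit mass. We assume that $\log f$ and its derivatives in $z=(x,v)$ up to order three are continuous, and that for some $c_0,C_0>0$,
\begin{equation}\label{H}
f(t,z)\leq C_0e^{-c_0|z|},\qquad |\nabla_z^k\log f(t,z)|\leq C_0(1+|z|)^{C_0}\quad\text{for }k=1,2,3 .
\end{equation}
We write $f_t:=f(t,\cdot)$.

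\begin{rem}
Assumption \eqref{H} involves no smallness. If it holds at $t=0$, as for any finite mixture of Gaussians, then it holds on $[0,T]$ for every $T$. Indeed, by \cite{LiPe} there is a global solution whose field is bounded on $[0,T]$. Hence the characteristics change $1+|z|$ by a bounded factor and $f$ decays exponentially. Then $\rho$ is bounded, $E$ is log-Lipschitz and the flow is H\"older continuous. Alternating Schauder estimates for $E$ with the regularity of the flow bounds the derivatives of the flow and of its inverse up to order three.
\end{rem}

\subsection{The pruned Coulomb system}

We fix $\kappa\in(0,1/100]$ and set
$$
\Lambda:=N^\kappa,\qquad \ell:=\log N,\qquad \sigma:=N^{-1/3}\Lambda^{-2},\qquad t_k:=k\sigma,\qquad
\mathcal D:=\{2^j\Lambda/N:\ j\geq0\}\cap(0,1].
$$
Two points $z=(x,v)$ and $z'=(x',v')$ are called \emph{neighbours} if $|v|,|v'|\leq\ell^2$ and $|x-x'|\leq\ell^3\sigma$. We describe their free encounter by
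\begin{equation}\label{defq}
r(s):=x-x'+s(v-v'),\qquad b:=\min_{0\leq s\leq\sigma}|r(s)|,\qquad u:=\max\Big(|v-v'|,\frac b\sigma\Big),\qquad q(z,z'):=b\,u^2 .
\end{equation}
One may think of $1/(Nq)$, when it is small, as the angle of deflection.

\begin{defi}\label{defF}
A finite family of points of $\R^6$ is a \emph{forbidden group} if it consists of
\begin{itemize}
\item[(F1)] one point with $|z|>\ell^2$; or
\item[(F2)] two points with $|x-x'|\leq1/N$; or
\item[(F3)] $\lceil\ell\rceil$ points whose positions lie within $N^{-1/3}$ of one of them; or
\item[(F4)] a point $z$ and two neighbours $z',z''$ of $z$ with $q(z,z')\,q(z,z'')\leq\Lambda^2\sigma/N$; or
\item[(F5)] $m_a:=\lceil\Lambda(1+N^2\sigma a^2)\rceil$ disjoint pairs of neighbours with $q\leq a$, for some $a\in\mathcal D$.
\end{itemize}
In the attractive case only, we also forbid
\begin{itemize}
\item[(F6)] two neighbours with $q\leq\Lambda/N$.
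\end{itemize}
A configuration which contains no forbidden group is called \emph{clean}.
\end{defi}

The \emph{pruned system} is defined as follows. At each time $t_k$, $k\geq0$, we remove forbidden groups one after the other until the configuration is clean. Each time we take the first one in a fixed enumeration of the sets of labels. On $[t_k,t_{k+1})$ the remaining particles solve \eqref{Newton}, with the same factor $1/N$ and with the sum restricted to the remaining labels. This rule is deterministic, and it depends neither on $f$ nor on $T$. We denote by $A(t)$ the set of remaining labels, taken right-continuous in $t$, and we set
$$
M(t):=N-|A(t)|,\qquad \mu_t:=\frac1N\sum_{i\in A(t)}\delta_{z_i(t)},\qquad \mu^{\rm in}:=\frac1N\sum_{i=1}^N\delta_{z_i(0)} .
$$

\begin{prop}\label{propWD}
For $N$ large enough, depending only on $\kappa$, the pruned system is defined for all times and all initial data.
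\end{prop}

The next statement says that forbidden groups are rare for independent points. Let $\mathcal F_m\subset(\R^6)^m$ be the set of forbidden groups of $m$ points, and let
\begin{equation}\label{defGamma}
\Gamma:=\sup_{0\leq t\leq T}\ \sum_{m\geq1}\frac{(eN)^m}{m!}\,f_t^{\otimes m}(\mathcal F_m).
\end{equation}

\begin{prop}\label{propRare}
For $N$ large enough, $\Gamma\leq\sigma\Lambda^{-1}$ in the repulsive case and $\Gamma\leq\sigma\Lambda^3$ in the attractive case. In particular, in the repulsive case, the probability that $N$ independent characteristics of \eqref{VP} form a forbidden group at some time $t_k\leq T$ is at most $(T+1)N^{-\kappa}$.
\end{prop}

This distinguishes pruning from a cutoff. In the repulsive case the list only contains events which a typical independent sample never displays, and isolated collisions with a large deflection are allowed. Proposition \ref{propRare} is proved in Section \ref{secRare} and Proposition \ref{propWD} in Section \ref{secWindow}.

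\subsection{Mean-field limit and Gaussian fluctuations on arbitrary time intervals}

For $t\in[0,T]$ and $\varphi\in C_b^2(\R^6)$, let $\psi^{t,\varphi}$ be the solution on $[0,t]$ of the dual linearized equation
\begin{equation}\label{dual}
\partial_s\psi+v\cdot\nabla_x\psi+E\cdot\nabla_v\psi+\int_{\R^6}K(x'-x)\cdot\nabla_v\psi(s,z')\,f_s(z')\,dz'=0,\qquad \psi(t,\cdot)=\varphi ,
\end{equation}
see Lemma \ref{lemDual}. Our main result is the following.

\begin{thm}\label{thmMain}
Assume \eqref{H} and take either sign in \eqref{Newton}. There are $C$ and $N_0$, depending only on $f$, $T$ and $\kappa$, such that the following holds for $N\geq N_0$, $t\in[0,T]$ and $\|\varphi\|_{C_b^2}\leq1$. With probability at least $1-\exp(-N^{1/3})$,
\begin{equation}\label{mainM}
M(t)\leq CN^{1/3+5\kappa}
\end{equation}
and
\begin{equation}\label{mainLin}
\big|\langle\mu_t-f_t,\varphi\rangle-\langle\mu^{\rm in}-f_0,\psi^{t,\varphi}(0,\cdot)\rangle\big|\leq CN^{-2/3+5\kappa}.
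\end{equation}
\end{thm}

Far fewer than $\sqrt N$ particles are removed, so that pruning is invisible even at the scale of the fluctuations.

\begin{cor}\label{corCLT}
For each $t\in[0,T]$, $\mu_t$ converges weakly to $f_t$ in probability. Moreover, for any finite family of times $s_a\in[0,T]$ and of functions $\varphi_a\in C_b^2(\R^6)$, the vector $\big(\sqrt N\,\langle\mu_{s_a}-f_{s_a},\varphi_a\rangle\big)_a$ converges in law to a centred Gaussian vector. Its covariance is that of $\big(\psi^{s_a,\varphi_a}(0,z)\big)_a$ when $z$ has law $f_0$.
\end{cor}

\begin{rem}
Theorem \ref{thmMain} is not the mean-field limit for the unpruned system, since we do not prove that $M(T)=0$. For that system it gives a continuation criterion. The two dynamics coincide until the first removal. Hence, outside an event of probability $\exp(-N^{1/3})$, either the solution of \eqref{Newton} satisfies \eqref{mainLin}, or it contains a forbidden group at some time $t_k\leq t$.
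\end{rem}

Theorem \ref{thmMain} follows from a bound on the nonlinear term. For $\bar t\leq T$, we say that a $C^1$ field $h:[0,\bar t]\times\R^6\to\R^3$ is \emph{admissible} if
$$
|h|+|\partial_th|+|\nabla_zh|\leq C_h(1+|z|)^{C_h}
$$
for some $C_h$. We then set
\begin{equation}\label{defQ}
Q_h(t):=N\iint_{x\neq x'}h(t,z)\cdot K(x-x')\,d(\mu_t-f_t)(z)\,d(\mu_t-f_t)(z').
\end{equation}

\begin{thm}\label{thmQ}
Let $h$ be admissible on $[0,\bar t]$. There are $C$ and $N_0$, depending only on $f$, $T$, $\kappa$ and $C_h$, such that for $N\geq N_0$, with probability at least $1-\exp(-N^{1/3})$,
$$
M(\bar t)+\sup_{0\leq t\leq\bar t}\Big|\int_0^tQ_h(s)\,ds\Big|\leq CN^{1/3+5\kappa}.
$$
\end{thm}

Theorem \ref{thmQ} is proved in Section \ref{secQ}. Theorem \ref{thmMain} and Corollary \ref{corCLT} are deduced from it in Section \ref{secMain}.

Several ingredients come from earlier work. The comparison with $f_t^{\otimes N}$, in which the field $\nabla_v\log f$ appears, is the relative entropy method of \cite{JW}. Averaging the singular force over short time intervals goes back to \cite{HJ}. Encounters are classified by impact parameter and relative speed in \cite{Grass,FP,HL1}, and volumes measured at several times are central to \cite{HL1}. For hard spheres, conditioning on a grid of times and truncating the dynamics are used in \cite{BGSS} and \cite{DHM} respectively. The additional ingredient here is Lemma \ref{lemLiouville}.

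\subsection{A few open questions on the pruned system}

\begin{itemize}
\item Proposition \ref{propRare} suggests that $\PP(M(T)=0)\to1$ in the repulsive case. By Theorem \ref{thmMain}, this would give the mean-field limit and the central limit theorem for \eqref{Newton} on every bounded time interval.
\item The exponent $1/3$ in \eqref{mainM} is that of the number of intervals $[t_k,t_{k+1})$, and we use no cancellation between different intervals. A first step would be to replace it by an arbitrarily small exponent.
\item Our proof needs $f>0$. It does not cover the compactly supported data of \cite{HL1,HL2}, for which one collision may send a particle outside the support of $f_t$.
\end{itemize}

\section{A few preliminary tools}

\subsection{Notations}

From now on $N$ is large. We write $X\lesssim Y$ for $X\leq CY$, and $X\preceq Y$ for $X\leq C\ell^CY$, where $C$ depends only on $f$, $T$, $\kappa$ and $C_h$. Any power of $\ell$ is negligible with respect to $\Lambda$. We often use that $N\sigma^3=\Lambda^{-6}\leq1$.

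Let $\chi$ be smooth and radial, with values in $[0,1]$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. We split
$$
K=K_1+K_2,\qquad K_1:=\chi(\cdot/\sigma)K ,
$$
and accordingly $Q_h=Q_h^1+Q_h^2$. Both kernels are odd, $K_2(0)=0$, and
\begin{equation}\label{kernels}
\|K_1\|_{L^1}\lesssim\sigma,\qquad|\nabla^kK_1(x)|\lesssim|x|^{-2-k},\qquad|\nabla^kK_2(x)|\lesssim(\sigma+|x|)^{-2-k}\quad\text{for }k=0,1 .
\end{equation}

A configuration of at most $N$ points is called \emph{sparse} if $|z_i|\leq\ell^3$ for all $i$, and if each ball of radius $N^{-1/3}$ contains at most $\ell^2$ positions. A ball of radius $R\geq N^{-1/3}$ then contains $\preceq NR^3$ positions. Summing over dyadic shells gives, for $y\in\R^3$ and $R\leq1$,
\begin{equation}\label{sparse}
\frac1N\sum_{|y-x_j|\leq R}\frac1{(\sigma+|y-x_j|)^{2}}\preceq\frac1{N\sigma^2}+R,\qquad
\frac1N\sum_j\frac1{(\sigma+|y-x_j|)^{3}}\preceq\frac1{N\sigma^3}.
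\end{equation}
Note that $1/(N\sigma^2)\leq N^{-1/4}$. Being clean and being sparse both pass to subconfigurations.

\subsection{Concentration and decoupling}

We use Talagrand's inequality \cite{Tal}, see also \cite{Bou}, in the following form. For $\mathcal H=\R$ it is Bernstein's inequality.

\begin{lem}\label{lemTal}
Let $Y_1,\dots,Y_n$ be independent centred variables in a separable Hilbert space $\mathcal H$. Assume that $\|Y_j\|\leq B$, and that $\sum_j\EE\langle\xi,Y_j\rangle^2\leq W$ for every unit vector $\xi$. Then for $\lambda\geq1$, with probability at least $1-e^{-\lambda}$,
$$
\Big\|\sum_jY_j\Big\|\leq C\Big(\Big(\sum_j\EE\|Y_j\|^2\Big)^{1/2}+\sqrt{W\lambda}+B\lambda\Big),
$$
where $C$ is universal.
\end{lem}

\begin{lem}\label{lemDec}
Let $a_{ij}$, $1\leq i\neq j\leq n$, be random variables with $\sum|a_{ij}|\leq B$ on an event $\Omega$. For $I\subset\{1,\dots,n\}$ let $\Sigma_I:=\sum_{i\in I,\,j\notin I}a_{ij}$. Then for $y>0$,
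$$
\PP\Big(\Omega,\ \Big|\sum_{i\neq j}a_{ij}\Big|>4y+4\Big)\leq B\max_I\PP\big(\Omega,\ |\Sigma_I|>y\big).
$$
\end{lem}

\begin{proof}
The full sum is four times the average of $\Sigma_I$ over all subsets $I$. On the event in the left hand side, the proportion of subsets with $|\Sigma_I|>y$ therefore exceeds $1/B$. We conclude by Markov's inequality.
\end{proof}

\subsection{Free encounters}

For two neighbours one has $u\leq\ell^3$, and hence
\begin{equation}\label{qbounds}
q\leq\ell^6b\leq\ell^9\sigma .
\end{equation}

\begin{lem}\label{lemFree}
Let $z,z'$ be neighbours with $q\geq1/N$. Then for $s\in[0,\sigma]$,
$$
\int_0^\sigma\frac{ds'}{|r(s')|^2}\preceq\frac1q,\qquad\int_0^s\frac{s-s'}{|r(s')|^2}\,ds'\preceq\frac{|r(s)|}q .
$$
\end{lem}

\begin{proof}
Let $s_*$ minimize $|r|$ on $[0,\sigma]$. Then $|r(s)|^2\geq b^2+|v-v'|^2(s-s_*)^2$ on this interval, and $(b/\sigma)|s-s_*|\leq b$. Thus $|r(s)|\gtrsim b+u|s-s_*|$. The first integral is $\lesssim1/(bu)=u/q$. For the second one we write $s-s'\leq|s-s_*|+|s'-s_*|$ and obtain the bound
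$$
\frac{C|s-s_*|}{bu}+\frac C{u^2}\log\Big(1+\frac{u\sigma}b\Big)\preceq\frac{u|s-s_*|+b}{bu^2}.
$$
Here we used $b\geq\ell^{-6}/N$ to bound the logarithm.
\end{proof}

\begin{lem}\label{lemPair}
For $t\in[0,T]$, $z'\in\R^6$ and $a\geq N^{-2}$,
$$
f_t\big(\{z:\ z\text{ is a neighbour of }z'\text{ and }q(z,z')\leq a\}\big)\preceq\sigma a^2 .
$$
\end{lem}

\begin{proof}
Since $f$ is bounded, it is enough to bound the volume. If $w/2<u\leq w$ and $q\leq a$, then $|v-v'|\leq w$ and $b\leq b_w:=\min(4a/w^2,\sigma w)$. For fixed $v$, the point $x$ lies within $b_w$ of a segment of length at most $\sigma w$. The volume of this part of the set is therefore
$$
\lesssim w^3\,b_w^2\,\sigma w\lesssim\sigma\min(a^2,\sigma^2w^6).
$$
We sum over dyadic $w\leq2\ell^3$. There are $O(\ell)$ values with $w\geq1/N$, and the others contribute $\lesssim\sigma^3N^{-6}\leq\sigma a^2$.
\end{proof}

\subsection{The dual linearized equation}

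By \eqref{H}, the derivatives of $f$ in $z$ up to order three decay exponentially. Since $K\in L^1+L^\infty$, the field $E$ is bounded together with its derivatives up to order three.

\begin{lem}\label{lemDual}
If $\|\varphi\|_{C_b^2}\leq1$, then \eqref{dual} has a unique solution which is bounded in $C^2_b(\R^6)$, and the bound depends only on $f$ and $T$. The fields $\nabla_v\psi^{t,\varphi}$ and $\nabla_v\log f$ are admissible, with constants depending only on $f$ and $T$.
\end{lem}

\begin{proof}
After an integration by parts, the integral in \eqref{dual} is the convolution of $K$ with $\int\psi\,\nabla_vf\,dv$. This is a bounded operator on $C_b^2$, uniformly in time. The flow of $(v,E)$ has bounded derivatives of order one and two. Duhamel's formula along this flow and a Picard iteration give the first claim. Differentiating \eqref{dual} in $v$ yields
$$
\partial_s\nabla_v\psi=-\nabla_x\psi-(v\cdot\nabla_x+E\cdot\nabla_v)\nabla_v\psi ,
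$$
and $\log f$ satisfies the same identity. This gives the second claim.
\end{proof}

\section{Proof of Proposition \ref{propRare}}\label{secRare}

We bound the contribution of each type of group to the sum in \eqref{defGamma}.

Type (F1) contributes $\lesssim Ne^{-c_0\ell^2/2}$. Since $\rho$ is bounded, type (F2) contributes $\lesssim1/N$. Type (F3), with $m=\lceil\ell\rceil$, contributes at most
$$
\frac{(eN)^m}{m!}\,m\Big(\frac CN\Big)^{m-1}=eN\,\frac{(eC)^{m-1}}{(m-1)!},
$$
which is smaller than any power of $1/N$.

For (F4), let $a:=\Lambda^2\sigma/N$ and $a_0:=a/(\ell^9\sigma)$, and condition on $z$. There are two possibilities. Either $q(z,z')\leq a_0$, and then $q(z,z'')\leq a/a_0$ by \eqref{qbounds}. Or $c<q(z,z')\leq2c$ for some $c=2^ja_0\leq\ell^9\sigma$, and then $q(z,z'')\leq a/c$. By Lemma \ref{lemPair} and independence, each of these $O(\ell)$ events has probability $\preceq\sigma^2a^2$. So type (F4) contributes
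$$
\preceq N^3\sigma^2a^2=N\sigma^4\Lambda^4=\sigma\Lambda^{-2}.
$$

For (F5), fix $a\in\mathcal D$ and let $m:=m_a$. Two independent points are neighbours with $q\leq a$ with a probability $p\preceq\sigma a^2$. There are $(2m)!/(2^mm!)$ pairings of $2m$ points. The contribution is thus at most
$$
\frac{(e^2N^2p)^m}{m!}\leq\Big(\frac{e^3N^2p}m\Big)^m\leq2^{-\Lambda},
$$
and $\mathcal D$ has $O(\ell)$ elements.

Finally, type (F6) contributes $\preceq\sigma\Lambda^2$ by Lemma \ref{lemPair}. This proves both bounds on $\Gamma$. The expected number of forbidden groups among $N$ independent points of law $f_t$ is at most $\Gamma$. A union bound over the times $t_k\leq T$ ends the proof.

\section{Proof of Proposition \ref{propWD} and estimates between two prunings}\label{secWindow}

This section is deterministic. We fix a clean configuration of at most $N$ points at a time $t_k$, and we write $s=t-t_k$.

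\subsection{Clean configurations}

By a \emph{pair} we now mean a pair $\alpha=\{i,j\}$ of neighbours at $s=0$. Its parameters \eqref{defq} are denoted by $r_\alpha$, $b_\alpha$ and $q_\alpha$. Two distinct pairs are \emph{adjacent} if they share a label. We call $\alpha$ \emph{hard} if $q_\alpha\leq\Lambda/N$, and \emph{soft} otherwise. We set
$$
p_\alpha:=\begin{cases}1&\text{if $\alpha$ is hard},\\ 1/(Nq_\alpha)&\text{if $\alpha$ is soft},\end{cases}
\qquad q_1:=\frac\Lambda{N\sigma}.
$$

Since there is no group (F3), each point has at most $\ell$ neighbours, and each ball of radius $2N^{-1/3}$ contains $\lesssim\ell$ positions. Since there is no group (F4),
\begin{equation}\label{adjacent}
q_\alpha q_\beta>\Lambda^2\sigma/N\qquad\text{for adjacent pairs }\alpha,\beta .
\end{equation}
By \eqref{qbounds}, it follows that no pair is adjacent to a hard pair. In the attractive case there is no hard pair at all.

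\begin{lem}\label{lemCount}
There holds
$$
\sum_\alpha p_\alpha\preceq\frac\Lambda\sigma,\qquad\sum_{q_\alpha<q_1}p_\alpha\preceq\Lambda^2,\qquad\sum_\alpha\min\Big(\sigma,\frac{p_\alpha^2}\sigma\Big)\preceq\Lambda .
$$
\end{lem}

\begin{proof}
Let $a\in\mathcal D$. A maximal family of disjoint pairs with $q_\alpha\leq a$ has fewer than $m_a$ elements, and every pair with $q_\alpha\leq a$ meets one of them. Hence there are $\preceq\Lambda(1+N^2\sigma a^2)$ such pairs. In particular there are $\preceq\Lambda$ hard pairs.

A soft pair with $a/2<q_\alpha\leq a$ has $p_\alpha\leq\min(1,2/(Na))$. This class thus contributes $\preceq\Lambda(1+N\sigma a)$ to the first two sums, and $\preceq\Lambda$ to the third one. There are $O(\ell)$ classes. In the first sum $a\preceq\sigma$, and $N\sigma^2\leq1/\sigma$. In the second sum $a\leq2q_1$.
\end{proof}

\subsection{The trajectories}

For $\alpha=\{i,j\}$ let $y_\alpha(s):=x_i(s)-x_j(s)$, with the same orientation as $r_\alpha$. Let $P_\alpha$ be the largest $p_\beta$ among the pairs $\beta$ equal or adjacent to $\alpha$. The next lemma contains Proposition \ref{propWD}.

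\begin{lem}\label{lemTraj}
The solution of \eqref{Newton} exists for $s\in[0,\sigma]$ and stays sparse. Two particles which do not form a pair stay at a distance larger than $\sigma$. Every pair satisfies
\begin{equation}\label{impulse}
\int_0^\sigma\frac{ds}{N|y_\alpha(s)|^2}\preceq p_\alpha .
\end{equation}
If $\alpha$ is soft and $i\in\alpha$, then on $[0,\sigma]$,
\begin{equation}\label{deviation}
|y_\alpha-r_\alpha|\leq\tfrac12|r_\alpha|,\qquad|y_\alpha-r_\alpha|\preceq\sigma P_\alpha,\qquad|z_i(s)-z_i(0)|\preceq P_\alpha+\sigma .
\end{equation}
\end{lem}

\begin{proof}
Consider the largest subinterval of $[0,\sigma]$ starting at $0$ on which the solution exists, all speeds are at most $4\ell^2$, and the first inequality of \eqref{deviation} holds for all soft pairs. We shall improve both bounds on this interval.

Each particle moves by at most $4\ell^2\sigma$. So the configuration is sparse, and only pairs can come within distance $\sigma$. By \eqref{kernels} and \eqref{sparse}, the field $F_2:=N^{-1}\sum_jK_2(\cdot-x_j)$ satisfies
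\begin{equation}\label{F2}
\|F_2\|_\infty\preceq1,\qquad\|\nabla F_2\|_\infty\preceq\frac1{N\sigma^3}.
\end{equation}
The acceleration of particle $i$ is $F_2(x_i)$ plus the sum of $N^{-1}K_1(x_i-x_j)$ over its neighbours $j$.

\emph{Soft pairs.} Lemma \ref{lemFree} gives \eqref{impulse} for soft pairs, on the interval under consideration. A particle which belongs to no hard pair thus changes its velocity by $\preceq\sigma+1/\Lambda$. Its speed stays below $2\ell^2$.

Let $\alpha=\{i,j\}$ be soft. We integrate $\ddot y_\alpha$ twice and bound three contributions to $y_\alpha(s)-r_\alpha(s)$.
\begin{itemize}
\item The term $2N^{-1}K_1(y_\alpha)$ contributes $\preceq|r_\alpha(s)|/(Nq_\alpha)\leq|r_\alpha(s)|/\Lambda$, by Lemma \ref{lemFree}.
\item There are at most $2\ell$ adjacent pairs $\beta$, and they are soft. By \eqref{adjacent} and \eqref{qbounds}, each of them contributes $\preceq\sigma p_\beta\leq q_\alpha/\Lambda^2\preceq b_\alpha/\Lambda^2$.
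\item Since $|y_\alpha|\preceq\sigma$, the term $F_2(x_i)-F_2(x_j)$ contributes $\preceq1/N\leq q_\alpha/\Lambda\preceq b_\alpha/\Lambda$.
\end{itemize}
Hence $|y_\alpha-r_\alpha|\preceq|r_\alpha|/\Lambda$, and so $|y_\alpha-r_\alpha|\leq|r_\alpha|/4$. The first two contributions are also $\preceq\sigma P_\alpha$ by \eqref{impulse}, and $1/N\preceq\sigma p_\alpha$ by \eqref{qbounds}. This gives the second inequality of \eqref{deviation}. The third one follows from \eqref{impulse} and \eqref{F2}.

\emph{Hard pairs.} Here the force is repulsive. A hard pair has no adjacent pair, so the other particles exert a force $\preceq1$ on its two members. Thus $y=y_\alpha$ solves $\ddot y=2N^{-1}y/|y|^3+\eta$ with $|\eta|\preceq1$. The quantity
$$
\Big(|\dot y|^2+\frac4{N|y|}\Big)^{1/2}
$$
has derivative at most $|\eta|$. It is initially at most $2\ell^2+2$, since there is no group (F1) or (F2). Therefore $|\dot y|\leq2\ell^2+3$, and $|y|$ is bounded from below. The centre of mass has speed at most $\ell^2+1$, so both speeds stay below $3\ell^2$. Moreover
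$$
\frac{d^2}{ds^2}|y|\geq\frac2{N|y|^2}-|\eta| ,
$$
and an integration gives \eqref{impulse}.

All the distances are bounded from below, and both bounds have been strictly improved. So the interval is the whole of $[0,\sigma]$.
\end{proof}

\subsection{The short-range part of the nonlinear term}

Let $h$ be admissible. We define
$$
\Theta_k(z,z'):=\frac1N\,h(t_k,z)\cdot\int_0^\sigma K_1(r(s))\,ds
$$
if $z,z'$ are neighbours with $q(z,z')\geq q_1$, and $\Theta_k(z,z'):=0$ otherwise. To a configuration at time $t_k$ we associate
\begin{equation}\label{defU}
U_{h,k}:=\sum_{i\neq j}\Theta_k(z_i,z_j).
\end{equation}

\begin{lem}\label{lemPredict}
If $t_k\leq t\leq\min(t_{k+1},\bar t)$, then $\int_{t_k}^t|Q_h^1|\preceq\Lambda/\sigma$. If $t_{k+1}\leq\bar t$, then
$$
\Big|\int_{t_k}^{t_{k+1}}Q^1_h(t)\,dt-U_{h,k}\Big|\preceq\Lambda^2 .
$$
\end{lem}

\begin{proof}
The functions $\rho$ and $\int hf\,dv$ are Lipschitz in $x$. Since $K_1$ is odd and supported in $B(0,\sigma)$, their convolutions with $K_1$ are $\lesssim\sigma^2$. Along the trajectories, $h$ and its derivatives are $\preceq1$. Expanding \eqref{defQ}, we get
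$$
\Big|Q^1_h-\frac1N\sum_{i\neq j}h(t,z_i)\cdot K_1(x_i-x_j)\Big|\preceq N\sigma^2\leq\frac1\sigma .
$$
Only pairs contribute to this sum. The first claim follows from \eqref{impulse} and Lemma \ref{lemCount}.

For the second claim, the same two results show that the pairs with $q_\alpha<q_1$ contribute $\preceq\Lambda^2$ to the integral. They do not appear in $U_{h,k}$.

Now let $q_\alpha\geq q_1$, so that $\alpha$ is soft and $p_\alpha\leq\sigma$. Let $\Delta_\alpha$ be the difference between its contributions to the integral and to $U_{h,k}$. Both are $\preceq p_\alpha$, whence $|\Delta_\alpha|\preceq\sigma$. On the other hand, by \eqref{kernels} and \eqref{deviation},
$$
|K_1(y_\alpha)-K_1(r_\alpha)|\preceq\frac{\sigma P_\alpha}{b_\alpha|r_\alpha|^2},
$$
and $h$ varies by $\preceq P_\alpha+\sigma$ along each of the two trajectories. By \eqref{qbounds} we have $1\preceq\sigma/b_\alpha\preceq\sigma/q_1\leq1/\sigma$. Lemma \ref{lemFree} then gives $|\Delta_\alpha|\preceq p_\alpha(P_\alpha/\sigma+\sigma)$. Combining the two bounds,
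$$
|\Delta_\alpha|\preceq\min\Big(\sigma,\frac{P_\alpha^2}\sigma\Big)+\sigma p_\alpha .
$$
Each pair is adjacent to at most $2\ell$ others, so $\sum_\alpha|\Delta_\alpha|\preceq\Lambda$ by Lemma \ref{lemCount}.
\end{proof}

\section{Proof of Theorem \ref{thmQ}}\label{secQ}

We first estimate $U_{h,k}$ and $Q_h^2$ for independent points. We then transfer these estimates to the pruned system.

\subsection{Estimates for independent points}

In this subsection $z_1,\dots,z_n$, with $n\leq N$, are independent with law $f_t$. We regard $U_{h,k}$ and $Q_h^2$ as functions of these points, with $\mu=N^{-1}\sum_{i\leq n}\delta_{z_i}$.

\begin{lem}\label{lemNear}
There is $C_1$ such that, for $t=t_k$ and $\lambda\geq\Lambda/\sigma$,
$$
\PP\big(\text{the configuration is clean and }|U_{h,k}|>C_1\sigma\lambda\big)\leq N^{C_1}e^{-\lambda}.
$$
\end{lem}

\begin{proof}
Fix $z'$ with $|z'|\leq\ell^2$. Lemma \ref{lemFree} gives $|\Theta_k(z,z')|\preceq1/(Nq)$. Summing over dyadic values of $q$ with Lemma \ref{lemPair}, we obtain
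\begin{equation}\label{Theta1}
\|\Theta_k(\cdot,z')\|_\infty\preceq\frac\sigma\Lambda,\qquad\int\Theta_k(z,z')^2f_t(z)\,dz\preceq\frac\sigma{N^2}.
\end{equation}

To bound the mean, fix $v$ with $|v|\leq\ell^2$. The integral $\int_0^\sigma K_1(r(s))\,ds$ vanishes unless $|x-x'|\leq(2\ell^2+1)\sigma$, in which case $z$ and $z'$ are neighbours. Consider the reflection $x\mapsto x^*$ given by
$$
x^*-x'=-(x-x')-\sigma(v-v').
$$
It turns $r(s)$ into $-r(\sigma-s)$. So it preserves $q$ and changes the sign of the integral. Moreover $|x-x^*|\preceq\sigma$ on the support, and $hf$ is Lipschitz. We symmetrize in $x$ and then integrate in $v$ to get
\begin{equation}\label{Theta2}
\Big|\int\Theta_k(z,z')f_t(z)\,dz\Big|\preceq\frac\sigma N\,\sigma\|K_1\|_{L^1}\lesssim\frac{\sigma^3}N .
\end{equation}

Fix $I\subset\{1,\dots,n\}$ and condition on $(z_j)_{j\notin I}$, which we may assume to be clean. Let $G(z):=\sum_{j\notin I}\Theta_k(z,z_j)$. For each $z$, at most $\ell+1$ terms are non-zero. By \eqref{Theta1}, \eqref{Theta2} and the Cauchy--Schwarz inequality,
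$$
\|G\|_\infty\leq\sigma,\qquad N\int G^2f_t\leq\Lambda\sigma,\qquad N\Big|\int Gf_t\Big|\leq1 .
$$
By Lemma \ref{lemTal}, with conditional probability at least $1-e^{-\lambda}$,
$$
\Big|\sum_{i\in I}G(z_i)\Big|\lesssim1+\sqrt{\Lambda\sigma\lambda}+\sigma\lambda\lesssim\sigma\lambda .
$$
Lemma \ref{lemDec}, with $B=N^2$, ends the proof.
\end{proof}

\begin{lem}\label{lemFar}
There is $C_1$ such that, for $t\leq\bar t$, $\Lambda/\sigma\leq\lambda\leq N^{2/5}$ and $n\geq N-\lambda$,
$$
\PP\big(\text{the configuration is sparse and }|Q^2_h|>C_1\lambda\big)\leq N^{C_1}e^{-\lambda}.
$$
\end{lem}

\begin{proof}
Let $\tilde h:=h(t,\cdot)\one_{|z|\leq\ell^3}$. On sparse configurations, replacing $h$ by $\tilde h$ changes $Q_h^2$ by at most $CN\sigma^{-2}\int_{|z|>\ell^3}|h|f_t\leq1$. Set $\nu_i:=\delta_{z_i}-(N/n)f_t$, and write $K_2*\nu_j$ for the convolution of $K_2$ with the spatial marginal of $\nu_j$. Then
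$$
Q^2_{\tilde h}=\frac1N\sum_{i,j}\big\langle\nu_i,\tilde h\cdot(K_2*\nu_j)\big\rangle .
$$
Since $K_2(0)=0$, the diagonal terms add up to $\preceq1$. All the terms are bounded by a power of $N$. By Lemma \ref{lemDec}, it is enough to fix $I$ and to estimate
$$
\Sigma_I=\sum_{i\in I}\langle\nu_i,G\rangle,\qquad\text{where}\quad G:=\tilde h\cdot F,\quad F:=\frac1N\sum_{j\notin I}K_2*\nu_j .
$$
Since $N-n\leq\lambda$, we have, uniformly in space,
$$
F=\frac1N\sum_{j\notin I}Y_j+O\Big(\frac\lambda N\Big),\qquad Y_j:=K_2(\cdot-x_j)-K_2*\rho .
$$

\emph{Mean square of $F$.} Let $\rho_h:=\int|h|^2f_t\,dv$, which is bounded and integrable, and let $\mathcal H:=L^2(\rho_h\,dx;\R^3)$. The $Y_j$ are centred and $\|Y_j\|_{\mathcal H}\lesssim\sigma^{-1/2}$. If $\|\xi\|_{\mathcal H}=1$, then $|\xi|\rho_h$ is bounded in $L^1\cap L^2$. Since $K\in L^1+L^\infty$ and $\rho\in L^1\cap L^\infty$,
$$
\EE\langle\xi,Y_j\rangle_{\mathcal H}^2\leq\int\big(|K|*(|\xi|\rho_h)\big)^2\rho\,dx\lesssim1 .
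$$
By Lemma \ref{lemTal}, outside an event of probability $e^{-\lambda}$,
\begin{equation}\label{FL2}
N\|F\|_{\mathcal H}^2\lesssim\frac1\sigma+\lambda+\frac{\lambda^2}{N\sigma}\lesssim\lambda .
\end{equation}

\emph{Supremum of $F$.} Let $R:=N^{-1/4}$ and split $K_2=\chi(\cdot/R)K_2+K_3$. If $(z_j)_{j\notin I}$ is sparse, the first part contributes $\preceq R$ to $N^{-1}\sum Y_j$, by \eqref{sparse}. For the second part we have $|K_3|\lesssim R^{-2}$ and $|K_3|^2*\rho\lesssim1/R$. By Lemma \ref{lemTal}, its contribution at a given point is
$$
\lesssim\sqrt{\frac\lambda{NR}}+\frac\lambda{NR^2}\lesssim N^{-1/10},
$$
outside an event of probability $e^{-\lambda}$. This contribution has Lipschitz constant $\lesssim R^{-3}$. We take a union bound over a grid of mesh $1/N$. Outside an event of probability $N^4e^{-\lambda}$, sparseness then implies
\begin{equation}\label{Fsup}
\sup_{|x|\leq\ell^3}|F(x)|\leq N^{-1/20}.
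\end{equation}

\emph{Conclusion.} We condition on $(z_j)_{j\notin I}$ and assume \eqref{FL2} and \eqref{Fsup}. Then $\|G\|_\infty\leq1$ and $N\int G^2f_t\lesssim\lambda$. The sum $\Sigma_I$ differs from $\sum_{i\in I}\big(G(z_i)-\int Gf_t\big)$ by at most $N-n\leq\lambda$. By Lemma \ref{lemTal}, $|\Sigma_I|\lesssim\lambda$ with conditional probability at least $1-e^{-\lambda}$.
\end{proof}

\subsection{Liouville's theorem at several times}

We come back to the pruned system. Let $\tau_i$ be the removal time of particle $i$, with $\tau_i=\infty$ if it is never removed. Set
$$
S(t):=\sum_{i=1}^N\Big(\log f_0\big(z_i(0)\big)-\log f_{\tau_i\wedge t}\big(z_i(\tau_i\wedge t)\big)\Big).
$$
This function is continuous and $S(0)=0$. Let $h_0:=\nabla_v\log f$. By \eqref{VP}, the derivative of $\log f_t(z_i(t))$ is $h_0(t,z_i)\cdot(\dot v_i-E(t,x_i))$. Since $\int h_0f\,dv=0$, the terms of \eqref{defQ} in which $z$ is integrated against $f_t$ vanish. Hence
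\begin{equation}\label{SQ}
S(t)=-\int_0^tQ_{h_0}(s)\,ds .
\end{equation}
We denote by $Z(t)$ the configuration of the remaining particles, listed by increasing labels.

\begin{lem}\label{lemLiouville}
Let $t\in[0,T]$, and let $\mathcal B_n\subset(\R^6)^n$ be Borel sets for $0\leq n\leq N$. Then
$$
\EE\Big[e^{M(t)-S(t)}\,\one\{Z(t)\in\mathcal B_{|A(t)|}\}\Big]\leq e^{(T+1)\Lambda^3}\max_nf_t^{\otimes n}(\mathcal B_n).
$$
\end{lem}

\begin{proof}
Let $t_k\leq t<t_{k+1}$. Fix disjoint sets of labels $R_0,\dots,R_k$, and let $n$ be the number of other labels. Let $\Omega$ be the event that, for each $j\leq k$, the set removed at time $t_j$ is $R_j$, and that $Z(t)\in\mathcal B_n$.

Consider the dynamics in which, whatever the initial data, the particles of $R_j$ are frozen at time $t_j$ and exert no force afterwards. Its map $\Phi$ from time $0$ to time $t$ is a composition of flows of divergence-free vector fields on open subsets of $\R^{6N}$. Thus $\Phi$ is injective and preserves volume on its open domain of definition.

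On $\Omega$, the map $\Phi$ sends the initial data to the points $\zeta_i:=z_i(\tau_i\wedge t)$. By definition of $S$,
$$
e^{-S(t)}\prod_if_0(z_i(0))=\prod_if_{\tau_i\wedge t}(\zeta_i),
$$
and the times $\tau_i\wedge t$ are constant on $\Omega$. Moreover $(\zeta_i)_{i\in R_j}$ belongs to the set $\mathcal U_{|R_j|}$ of the families which can be partitioned into forbidden groups. This condition involves no other particle. The change of variables $\Phi$ therefore gives
$$
\EE\big[e^{M(t)-S(t)}\one_\Omega\big]\leq f_t^{\otimes n}(\mathcal B_n)\prod_{j=0}^ke^{|R_j|}\,f_{t_j}^{\otimes|R_j|}(\mathcal U_{|R_j|}).
$$

We sum over $R_0,\dots,R_k$ and drop the condition that these sets be disjoint. For each $j$, a union bound over the partitions of $R$ yields
$$
\sum_{R\subset\{1,\dots,N\}}e^{|R|}f_{t_j}^{\otimes|R|}(\mathcal U_{|R|})\leq\prod_{\emptyset\neq J\subset\{1,\dots,N\}}\Big(1+e^{|J|}f_{t_j}^{\otimes|J|}(\mathcal F_{|J|})\Big)\leq e^\Gamma .
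$$
Finally $(k+1)\Gamma\leq(T+1)\Lambda^3$ by Proposition \ref{propRare}.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{thmQ}}

Below, $g$ stands for either of the two fields $h_0$ and $h$. Let $C_1\geq1$ be a constant for which Lemmas \ref{lemNear} and \ref{lemFar} hold for both fields. We set
$$
L_0:=\frac{\Lambda^3}\sigma=N^{1/3+5\kappa},\qquad L(t):=L_0\,e^{24C_1t}.
$$
Since $\kappa\leq1/100$, the value $\lambda=3L(t)$ lies in $[\Lambda/\sigma,N^{2/5}]$ for $t\leq T$ and $N$ large.

On the event $\{S(t)\leq L(t)\}$ one has $1\leq e^{L(t)-S(t)}$. Recall that $Z(t_k)$ is clean, and that $Z(t)$ is always sparse by Lemma \ref{lemTraj}. We claim that, for $t_k\leq\bar t$ and $t\leq\bar t$, each of the events
\begin{gather*}
\{S(t_k)\leq L(t_k),\ M(t_k)>3L(t_k)\},\\
\{S(t_k)\leq L(t_k),\ |U_{g,k}|>3C_1\sigma L(t_k)\},\\
\mathcal E_{g,t}:=\{S(t)\leq L(t),\ M(t)\leq3L(t),\ |Q_g^2(t)|>3C_1L(t)\}
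\end{gather*}
has probability at most $N^{C_1}\exp\big((T+1)\Lambda^3-2L_0\big)\leq e^{-L_0}$. For the first event, we apply Lemma \ref{lemLiouville} with $\mathcal B_n=(\R^6)^n$. For the second one, we combine it with Lemma \ref{lemNear}. For the third one, we combine it with Lemma \ref{lemFar}, taking $\mathcal B_n=\emptyset$ for $n<N-3L(t)$.

Since $|Q_g^2|\preceq N\sigma^{-2}$, Fubini's theorem and Markov's inequality give
$$
\PP\Big(\int_0^{\bar t}|Q_g^2(t)|\one_{\mathcal E_{g,t}}\,dt>1\Big)\leq N^2e^{-L_0}.
$$
So, with probability at least $1-\exp(-N^{1/3})$, this integral is at most $1$ for both fields, and none of the events of the first two kinds occurs. We assume this from now on.

Let $t_*$ be the largest time in $[0,\bar t]$ such that $S\leq L$ on $[0,t_*]$, and let $t\leq t_*$. As $M$ is constant between two prunings, $M\leq3L$ on $[0,t_*]$. We apply Lemma \ref{lemPredict} on each complete interval $[t_k,t_{k+1}]\subset[0,t]$, and on the last incomplete one. This gives
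\begin{align*}
\Big|\int_0^tQ_g\Big|
&\leq\sum_{t_{k+1}\leq t}|U_{g,k}|+\int_0^t|Q_g^2|+C\ell^C\frac{\Lambda^2}\sigma\\
&\leq6C_1\int_0^tL(s)\,ds+1+C\ell^C\frac{L_0}\Lambda\ \leq\ \frac12L(t).
\end{align*}
For $g=h_0$, the identity \eqref{SQ} yields $S(t_*)\leq L(t_*)/2$. By continuity, $t_*=\bar t$. The bound $M(\bar t)\leq3L(T)$ and the last display with $g=h$ then prove Theorem \ref{thmQ}.

\section{Proof of Theorem \ref{thmMain} and of Corollary \ref{corCLT}}\label{secMain}

Let $\psi:=\psi^{t,\varphi}$ and $h:=\nabla_v\psi$. By Lemma \ref{lemDual}, $h$ is admissible on $[0,t]$, with a constant independent of $t$ and $\varphi$. Let $\mathcal K(s,x)$ denote the integral term in \eqref{dual}. Between two prunings,
$$
\frac d{ds}\sum_{i\in A(s)}\psi(s,z_i)=\sum_{i\in A(s)}\Big(h(s,z_i)\cdot\big(\dot v_i-E(s,x_i)\big)-\mathcal K(s,x_i)\Big).
$$
On the other hand, by \eqref{VP} and \eqref{dual},
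$$
\frac d{ds}\int\psi f_s\,dz=-\int\mathcal K\rho\,dx=-\int h\cdot E\,f_s\,dz .
$$
Comparing with \eqref{defQ}, we find
$$
\frac d{ds}\,N\langle\mu_s-f_s,\psi(s,\cdot)\rangle=Q_h(s).
$$
Each removal, including those at time $0$, changes $N\langle\mu_s,\psi\rangle$ by at most $\|\psi\|_\infty$. Therefore
$$
N\big|\langle\mu_t-f_t,\varphi\rangle-\langle\mu^{\rm in}-f_0,\psi(0,\cdot)\rangle\big|\leq\Big|\int_0^tQ_h\Big|+\|\psi\|_\infty M(t),
$$
and Theorem \ref{thmMain} follows from Theorem \ref{thmQ}.

After multiplication by $\sqrt N$, the right hand side of \eqref{mainLin} is $O(N^{-1/6+5\kappa})$, which tends to zero. The quantity $\sqrt N\langle\mu^{\rm in}-f_0,\psi^{t,\varphi}(0,\cdot)\rangle$ is a normalized sum of independent, identically distributed, bounded and centred variables. The classical central limit theorem gives the second part of Corollary \ref{corCLT}. In particular $\langle\mu_t-f_t,\varphi\rangle\to0$ in probability for every $\varphi\in C_b^2(\R^6)$, which gives the first part.

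\end{document}
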